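\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{system}{System}
\theoremstyle{definition}
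\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Almost-sure exponential mixing and enhanced dissipation by randomly forced Euler and Navier--Stokes, uniformly in viscosity and diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a passive scalar advected by the two-dimensional Euler or Navier--Stokes equations with arbitrarily weak linear friction. The fluid is driven by a bounded random stirring of any strength, which is able to pause, and by plane-wave impulses that are arbitrarily rare in time and have a broad range of wave numbers. We prove that the scalar is almost surely mixed exponentially fast. The rate and the moments of the prefactor are uniform as both the viscosity $\nu$ and the diffusivity $\kappa$ tend to zero, and the values $\nu=0$ and $\kappa=0$ are included. Lagrangian chaos, dissipation on the optimal time scale $|\log\kappa|$ and the cumulative Batchelor law hold with the same uniformity. Earlier theorems of this kind for randomly forced fluids require a fixed positive viscosity. The proof uses no ergodic property of the fluid. Stretching is obtained from a reduction of the Euler equations along a trajectory to a hierarchy of Kelvin waves, and is converted into mixing by a norm of the scalar that is a supermartingale.
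\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

A dye carried by an incompressible velocity field $u_t$ obeys the advection-diffusion equation
\begin{equation}\label{eq:AD}
\partial_tg_t+u_t\cdot\nabla g_t=\kappa\Delta g_t,\qquad g_0=g .
\end{equation}
We work on $\T^2=\R^2/(2\pi\Z)^2$, and $g$ has mean zero. A randomly stirred fluid is expected to mix the dye exponentially fast, in the sense that
\begin{equation}\label{eq:mix}
\|g_t\|_{H^{-s}}\le De^{-\lambda t}\|g\|_{H^s}
\end{equation}
with a deterministic $\lambda>0$ and a random constant $D$. The mechanism is the stretching of material lines. It should therefore need neither the diffusivity of the dye nor the viscosity of the fluid.

For the stochastic Navier--Stokes equations, Bedrossian, Blumenthal and Punshon-Smith proved Lagrangian chaos \cite{BBPSchaos}, then \eqref{eq:mix} for $\kappa=0$ \cite{BBPSmix}, and then \eqref{eq:mix} uniformly in $\kappa$ \cite{BBPS}. The last paper is our starting point. It also gives dissipation on the time scale $|\log\kappa|$, and it led to a proof of the cumulative form of Batchelor's law \cite{Bat,BBPSbat}. Cooperman and Rowan \cite{CR} later obtained exponential mixing with only finitely many forced modes. Nersesyan, Zhang and Zhou \cite{NZZ} proved Lagrangian chaos for bounded noise. Agresti, Cooperman and Flynn \cite{ACF} treated forces that are smooth in time, as well as weakly active scalars. There is a parallel theory for prescribed random velocities that do not come from a fluid equation; see \cite{DKK,BCG,CIS,DD}.

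In all of these results on fluid equations the viscosity is fixed, and nothing is asserted about the rate as the Reynolds number tends to infinity. The restriction comes from the method. One proves ergodicity of Markov processes made of the velocity field and one or two particles, and this relies on the parabolic damping of high frequencies. Inviscid fluids are mentioned in \cite{ACF} as lying beyond the perturbation theory developed there. For the Euler equations with friction, stationary measures exist \cite{BF}, and uniqueness is proved in \cite{BFZ} when the friction is large.

In this paper we prove \eqref{eq:mix} uniformly in both $\nu$ and $\kappa$, and in particular for the Euler equations. The friction may be arbitrarily weak compared with the stirring, so the nonlinearity is not a perturbation. We do need the force to contain a small amount of broad-band noise, in the form of rare plane-wave impulses. The case of a purely large-scale force is not settled here; see Remark~\ref{rmk:scope}.

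\subsection{Randomly forced Euler and Navier--Stokes}

Let $\cB=\nabla^\perp\Delta^{-1}$ be the Biot--Savart operator on mean-zero functions. We fix a friction coefficient $\gamma>0$. Linear friction is the usual way to remove energy from the largest scales of two-dimensional turbulence \cite{BE}. The first part of the force is a stirring $f$.

\begin{assumption}[Bounded stirring]\label{a:bdd}
The random field $f$ is jointly measurable and has mean zero in $x$. There is a deterministic $F$ such that $\|f_t\|_{C^1}\le F$ for all $t\ge0$.
\end{assumption}

\begin{assumption}[The stirring can pause]\label{a:pause}
For all $T,\delta>0$ there is $\eta>0$ such that, for every integer $n\ge0$, almost surely
\[
\PP\Big(\int_n^{n+T}\|f_t\|_{L^2}\dd t\le\delta\ \Big|\ f|_{[0,n]}\Big)\ge\eta .
\]
\end{assumption}

Assumption~\ref{a:pause} holds if the restrictions of $f$ to the intervals $[n,n+1)$ are i.i.d.\ and their law has $0$ in its support. This is the standard setting for bounded noise; compare \cite{KNS}. We do not require $f$ to be non-degenerate, stationary or Markov.

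The second part of the force depends on an amplitude $a\ge1$, a probability $p\in(0,1)$ and a cutoff $K\ge2$. Let $\cW$ be a random set containing each integer $n\ge1$ independently with probability $p$. For each $n$ let $\log r_n$ be uniform on $[0,\log K]$, let $\sigma_n$ be uniform on the unit circle, and let $\vartheta_n$ be uniform on $\R/2\pi\Z$. All of these variables and $f$ are independent. Let $k_n\in\Z^2\setminus\{0\}$ be the lattice point nearest to $r_n\sigma_n$. Thus each octave of wave numbers below $K$ is equally likely.

\begin{system}[2D Euler and Navier--Stokes with friction]\label{sys}
For $\nu\ge0$ the vorticity solves
\[
\partial_t\omega_t+u_t\cdot\nabla\omega_t+\gamma\omega_t=\nu\Delta\omega_t+f_t+\sum_{n\in\cW}a\cos(k_n\cdot x+\vartheta_n)\,\delta(t-n),\qquad u_t=\cB\omega_t .
\]
\end{system}

We call the terms of the sum \emph{waves}, and we take solutions to be right-continuous in time. For every realization of the force and every mean-zero $\omega_0\in C^\alpha$, $0<\alpha<1$, there is a unique global solution that is locally bounded in $C^\alpha$. This is classical; see \cite{Yud,MB}.

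The proof produces positive thresholds $a_0,p_0,K_0$. We call $(a,p,K)$ \emph{admissible} if
\[
a\ge a_0(\gamma,F),\qquad p\le p_0(\gamma,F,a),\qquad K\ge K_0(\gamma,F,a,p).
\]
The force does not depend on $\nu$ or $\kappa$.

\subsection{Main results}

In the following statements $(a,p,K)$ is admissible, $\omega_0\in C^1$ has mean zero, and $u_t$ is given by System~\ref{sys}. Constants may depend on $\gamma$ and on the law of the force. They never depend on $\nu$ or $\kappa$.

\begin{theorem}[Uniform mixing]\label{thm:mix}
Suppose that Assumptions~\ref{a:bdd} and~\ref{a:pause} hold. There is $\delta_0>0$, and for all $s>0$ and $q\ge1$ there is $\lambda=\lambda(s,q)>0$, with the following property. For all $\nu,\kappa\in[0,\delta_0]$ and every $\omega_0$ there is a random constant $D$ such that almost surely
\[
\|g_t\|_{H^{-s}}\le De^{-\lambda t}\|g\|_{H^s}\qquad\text{for all $t\ge0$ and all mean-zero $g\in H^s$.}
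\]
Moreover $\E D^q\le C$, where $C$ depends only on $s$, $q$ and a bound for $\|\omega_0\|_{C^1}$.
\end{theorem}

\begin{theorem}[Enhanced dissipation]\label{thm:ED}
In the setting of Theorem~\ref{thm:mix}, let $\lambda=\lambda(1,q)$ and $\kappa>0$. There is a random constant $D'$, with the same type of moment bound, such that almost surely
\[
\|g_t\|_{L^2}\le D'\kappa^{-1}e^{-\lambda t}\|g\|_{L^2}\qquad\text{for all $t\ge0$ and all mean-zero $g\in L^2$.}
\]
The time scale $|\log\kappa|$ is optimal: $\|g_t\|_{L^2}^2\ge\|g\|_{L^2}^2-\kappa e^{Ct}\|g\|_{H^1}^2$, where $C$ depends only on a bound for $\|\omega_0\|_{C^1}$.
\end{theorem}

The next theorem does not use Assumption~\ref{a:pause}. It applies, for example, to any steady deterministic stirring.

\begin{theorem}[Lagrangian chaos]\label{thm:chaos}
Suppose that Assumption~\ref{a:bdd} holds, and let $\phi_t$ be the flow of $u_t$. There is $\delta_1>0$ such that for all $\nu\in[0,\delta_1]$, every $\omega_0$, every $x\in\T^2$ and every $\xi\ne0$,
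\[
\liminf_{t\to\infty}\frac1t\log|D\phi_t(x)\xi|\ge\frac p2\qquad\text{almost surely.}
\]
\end{theorem}

Let $P_N$ be the projection onto the Fourier modes $|k|\le N$.

\begin{corollary}[Cumulative Batchelor law]\label{cor:bat}
In the setting of Theorem~\ref{thm:mix}, take $g_0=0$ and add to \eqref{eq:AD} a source $b\,\dot\beta_t$. Here $b\in H^1$ is nonzero with mean zero, and $\beta_t$ is an independent Brownian motion. There is $C$, depending only on $b$ and a bound for $\|\omega_0\|_{C^1}$, such that
\[
C^{-1}\log N\le\E\|P_Ng_t\|_{L^2}^2\le C\log N\qquad\text{whenever } C\le N\le\kappa^{-1/2}\text{ and }t\ge\log N .
\]
\end{corollary}

\begin{remark}[Every bounded force is close to a mixing one]
The waves add to $\E\|\omega_t\|^2_{L^2}$ at the rate $pa^2/2$, which can be made as small as we wish. Any $f$ satisfying Assumption~\ref{a:bdd} also satisfies Assumption~\ref{a:pause} once it is switched off, independently on each unit interval, with some small probability. Hence every bounded force, deterministic or random, can be changed on an arbitrarily small fraction of the unit time intervals so that all the conclusions above hold.
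\end{remark}

\begin{remark}[Scope]\label{rmk:scope}
The waves are rare, but each one is strong compared with the strain produced by $f$, and $K$ is very large. Our proof needs both features. It does not cover the white-in-time forces of \cite{BBPS,CR}, or the equations without friction. The rate $\lambda$ is not explicit.
\end{remark}

\section{Outline}\label{sec:outline}

\subsection{Uniform mixing by decay of a negative Sobolev norm}

As in \cite{BBPS}, we represent diffusion by a stochastic flow. Let $\widetilde W$ be an independent planar Brownian motion, and let $\phi^\kappa_{s,t}$ be the flow of $\mathrm dX=u_t(X)\dd t+\sqrt{2\kappa}\dd\widetilde W$. It preserves area. Put
\[
\cU_{s,t}g=g\circ(\phi^\kappa_{s,t})^{-1},\qquad \cS^\kappa_{s,t}g=\widetilde\E\,\cU_{s,t}g,
\]
where $\widetilde\E$ averages over $\widetilde W$ only. Then $\cU_{s,t}$ is unitary on $L^2$, and $\cS^\kappa_{s,t}$ is the solution operator of \eqref{eq:AD}. We write $\E_n$ and $\PP_n$ for the conditional expectation and probability given the force and $\widetilde W$ up to time $n$.

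The first ingredient is a deterministic bound, proved in Section~\ref{sec:prelim}.

\begin{proposition}[Uniform regularity]\label{prop:reg}
Under Assumption~\ref{a:bdd} there are $\alpha\in(0,\frac12]$ and a ball $\cA\subset C^\alpha$, depending only on $\gamma,F,a,K$, with the following property. If $\|\omega_0\|_{C^\alpha}\le R$, then for every $\nu\ge0$ and every realization of the force,
\[
\sup_{t\ge0}\|u_t\|_{C^{1,\alpha}}\le C(R),\qquad\text{and}\qquad\omega_t\in\cA\quad\text{for }t\ge n_0(R).
\]
\end{proposition}

In particular, over a time interval of bounded length, $\cU$ and $\cS^\kappa$ are bounded on $H^s$ for $|s|\le1$ by a deterministic constant. Most of the paper is devoted to the next statement.

\begin{theorem}\label{thm:neg}
In the setting of Theorem~\ref{thm:mix} there are $\beta\in(0,1)$ and $c,\delta_0>0$ such that, for $\nu,\kappa\in[0,\delta_0]$, integers $0\le m\le n$ and mean-zero $g$,
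\[
\E\|\cU_{m,n}g\|_{H^{-\beta}}\le Ce^{-c(n-m)}\|g\|_{H^{-\beta}} .
\]
The constant $C$ depends only on a bound for $\|\omega_0\|_{C^1}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:mix} assuming Theorem~\ref{thm:neg}]
Let $X_{m,n}\le1$ be the norm of $\cS^\kappa_{m,n}:H^2\to H^{-2}$. Since $\|\cU_{m,n}e^{ik\cdot x}\|_{H^{-\beta}}\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:X}
\E X_{m,n}^2\le\sum_{k\ne0}|k|^{-4}\,\E\|\cU_{m,n}e^{ik\cdot x}\|_{H^{-\beta}}\le Ce^{-c(n-m)} .
\end{equation}
It suffices to treat $s\le1$. Interpolation with the $L^2$ bound gives $\|\cS^\kappa_{m,n}\|_{H^s\to H^{-s}}\le X_{m,n}^{s/2}$. We may therefore take $D=C\sup_ne^{\lambda n}X_{0,n}^{s/2}$, where the constant accounts for non-integer times. Then
\[
\E D^q\le C\sum_ne^{q\lambda n}(\E X_{0,n}^2)^{\min(1,qs/4)},
\]
which is bounded if $\lambda=\lambda(s,q)$ is small.
\end{proof}

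\subsection{Expansion on average}

The main step is to show that every tangent vector grows on average, whatever the present state of the fluid.

\begin{proposition}[Expansion]\label{prop:exp}
Under Assumption~\ref{a:bdd}, for admissible $(a,p,K)$, there are an integer $T\ge2/p$ and $\delta_1>0$ with the following property. For $\nu,\kappa\in[0,\delta_1]$, $n\ge n_0$, $x\in\T^2$ and $|\xi|=1$,
\[
\E_n\log|D\phi^\kappa_{n,n+T}(x)\xi|\ge pT/2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:chaos} assuming Proposition~\ref{prop:exp}]
Take $\kappa=0$. The increments of $\log|D\phi_t(x)\xi|$ over successive intervals of length $T$ are bounded. After time $n_0$ their conditional means are at least $pT/2$. The law of large numbers for bounded martingale differences completes the proof.
\end{proof}

The difficulty is that an inviscid fluid remembers how it has been deformed. Old vorticity survives at all scales, and it could conceivably steer the flow so that a given vector is contracted. A random change of the force does not obviously prevent this, since the whole fluid reacts to the change.

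A wave of very high frequency is different. The coarser part of the fluid does not react to it for a long time. Near a particle the wave sees only a linear velocity field, and a plane wave on a linear field is an exact solution of the nonlinear Euler equations, known as a Kelvin wave \cite{Kel,CC}. Its effect is to multiply the Jacobian by a random shear. If the shear is strong, it produces a gain in $\E\log|D\phi\,\xi|$ which the coarser flow cannot undo. Older waves of still higher frequency do react to the new wave, and they must be followed precisely.

In Section~\ref{sec:kelvin} we show that the velocity gradient along a trajectory is governed by a triangular system of ordinary differential equations, with one equation for each wave. In Section~\ref{sec:exp} we prove expansion for that system. Iterated Kelvin waves appear in the stability literature \cite{FH}, and bounding a Lyapunov exponent by Jensen's formula is an idea of Herman \cite{Her}.

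\subsection{From expansion to mixing}

Expansion on average makes the high frequencies of a scalar decay in a negative Sobolev norm. This observation is due to Bedrossian, Flynn and Punshon-Smith \cite{BFPS} and to DeWitt and Dolgopyat \cite{DD}. Low frequencies are usually handled through the ergodicity of the two-point motion, which is not available to us. We use only the following property.

\begin{proposition}[Low modes can be scrambled]\label{prop:scr}
Suppose that Assumptions~\ref{a:bdd} and~\ref{a:pause} hold. For every $N$ and every sufficiently large integer $T'$ there are $\eta,\delta_2>0$ such that, for $\nu,\kappa\in[0,\delta_2]$ and $n\ge n_0$,
\[
\PP_n\big(\|P_N\,\cU_{n,n+T'}P_N\|\le\tfrac18\big)\ge\eta .
\]
The norm is the operator norm on mean-zero $L^2$ functions.
\end{proposition}

Such rare events are useful only if their effect is not reversed afterwards. In Section~\ref{sec:mix} we combine the high-frequency decay with the unitarity of $\cU$ to build a norm, equivalent to that of $H^{-\beta}$, which is a supermartingale. Proposition~\ref{prop:scr} then forces this norm to decay exponentially.

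\begin{remark}[Order of the parameters]
Given $\gamma$ and $F$, we choose $a$, then $p$, then $K$. These determine $\alpha$ and $\cA$, then $T$ and $\beta$, and finally $\delta_0$. For this reason the bounds used to choose $K$ must not depend on $\cA$. Lemma~\ref{lem:lip}(a) supplies them.
\end{remark}

\subsection{Notation}

The torus carries normalized Lebesgue measure, and $\|h\|_{H^s}^2=\sum_{k\ne0}|k|^{2s}|\hat h(k)|^2$ for mean-zero $h$. We write $[h]_\alpha$ for the H\"older seminorm, which is the Lipschitz seminorm when $\alpha=1$. The Littlewood--Paley projections are $\Delta_j$. For $y,v\in\R^2$ we set $v^\perp=(-v_2,v_1)$, $y\wedge v=y_1v_2-y_2v_1$ and $\br y=(1+|y|^2)^{1/2}$. The matrix $\nabla u$ has entries $\partial_ju_i$, and $|\cdot|$ also denotes the operator norm of a matrix.

\section{Preliminaries}\label{sec:prelim}

By Duhamel's formula, $\omega_t=\omega_t^\flat+\sum_{n\in\cW}\zeta^n_t$, where
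\begin{equation}\label{eq:pieces}
\begin{aligned}
\omega^\flat_t&=e^{-\gamma t}\cS^\nu_{0,t}\omega_0+\int_0^te^{-\gamma(t-s)}\cS^\nu_{s,t}f_s\dd s,\\
\zeta^n_t&=\mathbf 1_{t\ge n}\,ae^{-\gamma(t-n)}\cS^\nu_{n,t}\cos(k_n\cdot x+\vartheta_n).
\end{aligned}
\end{equation}
We call the individual terms the \emph{pieces} created at the times $0$, $s$ and $n$. Define
\[
\Lambda(t)=e^{-\gamma t}\|\nabla\cB\cS^\nu_{0,t}\omega_0\|_\infty+\int_0^te^{-\gamma(t-s)}\|\nabla\cB\cS^\nu_{s,t}f_s\|_\infty\dd s+\sum_{n\in\cW}\|\nabla\cB\zeta^n_t\|_\infty .
\]
This bounds $\|\nabla u_t\|_\infty$, and also the velocity gradient generated by any subfamily of the pieces.

\subsection{Transport estimates}

The linear dependence on $\Sigma$ in the next lemma goes back to Vishik \cite{Vis}.

\begin{lemma}\label{lem:tr}
Let $h$ have mean zero, $h_t=\cS^\nu_{s,t}h$ and $\Sigma=\int_s^t\|\nabla u_\tau\|_\infty\dd\tau$. The following hold with a universal constant $C$.
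\begin{itemize}
\item[(a)] For $\alpha\in(0,1]$ we have $[h_t]_\alpha\le e^{\alpha\Sigma}[h]_\alpha$ and $\|\nabla\cB h_t\|_\infty\le C(\alpha^{-1}+\Sigma)\|h\|_{C^\alpha}$.
\item[(b)] If $h=\cos(k\cdot x+\vartheta)$, then
\[
\|\nabla\cB h_t\|_\infty\le C(1+\Sigma),\qquad[\nabla\cB h_t]_{1/2}\le Ce^\Sigma|k|^{1/2},\qquad[\cB h_t]_{1/2}\le Ce^\Sigma|k|^{-1/2}.
\]
\item[(c)] If $\|\omega_\tau\|_\infty\le M$ on $[s,t]$, then $\|\nabla\cB h_t\|_\infty\le Ce^{CM(t-s)}\|h\|_{C^1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the standard inequality $\|\Delta_j\nabla\cB h_t\|_\infty+2^j\|\Delta_j\cB h_t\|_\infty\le C\|\Delta_jh_t\|_\infty$. The map $\phi=\phi^\nu_{s,t}$ and its inverse have Lipschitz constant at most $e^\Sigma$, because the Brownian term cancels in the difference of two trajectories. This gives the first bound in (a). It also gives $\|\Delta_jh_t\|_\infty\le C\|h\|_{C^\alpha}\min(1,e^{\alpha\Sigma}2^{-\alpha j})$, and summing over $j\ge0$ proves the second bound.

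In (b) we have $h=\Div Z$ with $\|Z\|_\infty\le1/|k|$. Since $\phi$ preserves area, $h_t=\Div\widetilde\E[(D\phi\,Z)\circ\phi^{-1}]$. Hence
\[
\|\Delta_jh_t\|_\infty\le C\min\big(1,\ e^\Sigma|k|2^{-j},\ e^\Sigma2^j/|k|\big),
\]
and the three bounds follow.

In (c) the velocity is log-Lipschitz with constant $CM$. By Yudovich's estimate \cite{Yud,MB}, $\phi^{-1}$ is H\"older continuous with exponent $\alpha'=e^{-CM(t-s)}$ and a universal constant. Thus $\|\Delta_jh_t\|_\infty\le C2^{-\alpha'j}\|h\|_{C^1}$, and we sum over $j$.
\end{proof}

\subsection{Lipschitz bounds}

\begin{lemma}\label{lem:lip}
Suppose that Assumption~\ref{a:bdd} holds and that $\alpha^{-1}\|\omega_0\|_{C^\alpha}\le R$ for some $\alpha\in(0,1)$. The following hold for every $\nu\ge0$ and every realization.
\begin{itemize}
\item[(a)] There are constants $\Lambda_*(\gamma,F)$, $C_1(\gamma,F,a)$ and $C_2(\gamma,F,a,R)$ such that
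\[
\Lambda(t)\le\Lambda_*+\Xi(t).
\]
Here $\Xi(0)=C_2$, $\Xi'=-\frac\gamma4\Xi$ between waves, and $\Xi(n)=e^{C_1}(\Xi(n-)+C_1)$ for $n\in\cW$.
\item[(b)] There are constants $\Lambda_K(\gamma,F,a,K)$ and $C_3(\gamma,F,a,K,R)$ such that $\Lambda(t)\le\Lambda_K+C_3e^{-\gamma t/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) With a large universal constant $C$, let
\[
w(t)=CRe^{-\gamma t}+Ca\sum_{n\in\cW,\,n\le t}e^{-\gamma(t-n)}.
\]
Then $\|\omega_t\|_\infty\le F/\gamma+w(t)$. By Lemma~\ref{lem:tr}(a) and (b), the initial piece and the waves contribute to $\Lambda(t)$ at most
\[
w(t)+\int_0^te^{-\gamma(t-\tau)}w(\tau)\Lambda(\tau)\dd\tau .
\]
By Lemma~\ref{lem:tr}(a), the pieces of $f$ created before $t-\tau_0$ contribute at most
\[
\frac{CF}\gamma+\frac{CF}\gamma\int_0^te^{-\gamma\max(t-\tau,\tau_0)}\Lambda(\tau)\dd\tau .
\]
Fix $\tau_0=\tau_0(\gamma,F)$ with $CF\gamma^{-1}e^{-\gamma\tau_0/2}\le\gamma/4$. We bound the remaining pieces of $f$ by Lemma~\ref{lem:tr}(c). Altogether,
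\[
\Lambda(t)\le z(t)+Y(t),\qquad Y(t)=\int_0^te^{-\gamma(t-\tau)/2}\big(\tfrac\gamma4+w(\tau)\big)\Lambda(\tau)\dd\tau .
\]
Here $z(t)$ is an increasing function, determined by $\gamma$ and $F$, of the supremum of $w$ over $[(t-\tau_0)_+,t]$. Since $Y'\le(w-\frac\gamma4)Y+(\frac\gamma4+w)z$, we get
\begin{equation}\label{eq:volt}
\Lambda(t)\le z(t)+\int_0^t\exp\Big(-\frac\gamma4(t-\tau)+\int_\tau^tw\Big)\big(\tfrac\gamma4+w(\tau)\big)z(\tau)\dd\tau .
\end{equation}

Let $\#[s,t]$ be the number of waves in $[s,t]$. Choose $G_1(\gamma,F,a)$ and $G_2(\gamma,F,R)\ge\tau_0$ so that, for $\tau\ge G_2$, the initial term and the waves before $\tau-G_1$ contribute at most $1$ to $w(\tau-\tau_0)$. We split the integral in \eqref{eq:volt} into three parts.
\begin{itemize}
\item Suppose that $\tau\ge G_2$ and that there is no wave in $[\tau-G_1,t]$. Then $w\le1$ on $[\tau-\tau_0,t]$ and $\int_\tau^tw\le1/\gamma$. These $\tau$ contribute a constant depending only on $\gamma$ and $F$.
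\item Suppose that $\tau\ge G_2$ and that $n$ is the first wave in $[\tau-G_1,t]$. Then $\tau\le n+G_1$ and $\int_\tau^tw\le(1+Ca\,\#[n,t])/\gamma$. Also $w(\tau)$ and $z(\tau)$ are bounded in terms of $\gamma,F,a$. For a given $n$, these $\tau$ contribute at most $C_1e^{-\gamma(t-n)/4}e^{C_1\#[n,t]}$.
\item The times $\tau\le G_2$ contribute at most $C_2e^{-\gamma t/4}e^{C_1\#[0,t]}$.
\end{itemize}
The term $z(t)$ is bounded by the same three cases with $\tau=t$. This proves (a), since
\[
\Xi(t)=C_2e^{-\gamma t/4}e^{C_1\#[0,t]}+C_1\sum_{n\in\cW,\,n\le t}e^{-\gamma(t-n)/4}e^{C_1\#[n,t]} .
\]

(b) There is at most one wave per unit time, and its $C^1$ norm is at most $CaK$. We may therefore treat the waves exactly as we treated $f$, with sums in place of integrals and with $\tau_0$ depending on $a$ and $K$. This gives \eqref{eq:volt} with $w(t)=CRe^{-\gamma t}$. Only the first and third cases then occur.
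\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
Let $\alpha=\min(\frac12,\gamma/(2\Lambda_K))$. By Lemma~\ref{lem:tr}(a) and Lemma~\ref{lem:lip}(b), the $C^\alpha$ norm at time $t$ of a piece created at time $s$ is at most its initial norm multiplied by
\[
e^{-\gamma(t-s)/2}\exp\big(4C_3\gamma^{-1}e^{-\gamma s/4}\big).
\]
Summing over the pieces bounds $\|\omega_t\|_{C^\alpha}$, and Schauder's estimate then bounds $\|u_t\|_{C^{1,\alpha}}$. The second factor is at most $2$ for $s\ge s_0(R)$. The pieces created before $s_0(R)$ have total norm at most $1$ for $t\ge n_0(R)$. This gives a ball $\cA$ that does not depend on $R$.
\end{proof}

\section{Reduction to a hierarchy of Kelvin waves}\label{sec:kelvin}

In this section $\nu=\kappa=0$, and the argument is deterministic. Let $R$ be as in Lemma~\ref{lem:lip}. Fix $x$ and a unit vector $\xi$, and put $x_t=\phi^0_{0,t}(x)$ and $\xi_t=D\phi^0_{0,t}(x)\xi$. Then $\dot\xi_t=\nabla u_t(x_t)\xi_t$. The phase of the $n$th wave at the particle is
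\[
\theta_n=k_n\cdot x_n+\vartheta_n .
\]

\subsection{Kelvin waves}

For $v\ne0$ define the shear matrix $\Pi(v)$ by $\Pi(v)y=(y\wedge v)\,v/|v|^2$. It satisfies $|\Pi(v)|=1$ and $\Pi(v)^2=0$. Let $S_t$ be a bounded measurable path of traceless matrices, and let $\dot v_t=S_tv_t$ with $|v_0|=1$. Set
\begin{equation}\label{eq:kw}
\zeta^*(t,y)=ae^{-\gamma t}\cos(y\wedge v_t+\theta),\qquad U^*(t,y)=ae^{-\gamma t}\big(\sin(y\wedge v_t+\theta)-\sin\theta\big)\frac{v_t}{|v_t|^2}.
\end{equation}
The function $y\wedge v_t$ is transported by the field $S_ty$, and $U^*\cdot\nabla\zeta^*=0$. Hence $(\zeta^*,U^*)$ solves
\begin{equation}\label{eq:plane}
\partial_t\zeta+(S_ty+U)\cdot\nabla\zeta+\gamma\zeta=0,\qquad\curl U=\zeta,\qquad\Div U=0,\qquad U(t,0)=0
\end{equation}
on $\R^2$. Its gradient at the origin is $\nabla U^*(t,0)=ae^{-\gamma t}\cos\theta\,\Pi(v_t)$. We need uniqueness in a class of functions that do not decay.

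\begin{lemma}\label{lem:uniq}
Let $(\zeta,U)$ solve \eqref{eq:plane} on a bounded time interval, with $\zeta$ continuous and $\zeta(0)=\zeta^*(0)$. Suppose that $\|\zeta\|_{W^{1,\infty}}$, $\|\nabla U\|_\infty$, $[\nabla U]_{1/2}$ and $[U]_{1/2}$ are bounded in time. Then $U=U^*$.
\end{lemma}

\begin{proof}
Let $V=U-U^*$ and
\[
d(t)=\int_0^t\sup_y\br y^{-3/4}|V(s,y)|\dd s .
\]
The integrand is bounded, since $|V(s,y)|\le C|y|^{1/2}$. The function $\rho=\curl V$ vanishes initially and solves
\[
\partial_t\rho+(S_ty+U)\cdot\nabla\rho+\gamma\rho=-\Div(V\zeta^*).
\]
The flow of $S_ty+U$ is $C^1$ and bi-Lipschitz, preserves area, and fixes the origin. We apply Duhamel's formula and push the vector field $V\zeta^*$ forward, as in the proof of Lemma~\ref{lem:tr}(b). This gives $\rho=\Div Z$ with $|Z(t,y)|\le Cd(t)\br y^{3/4}$.

Fix $t$ with $d=d(t)\le\frac12$. If $d=0$, then $V$ is harmonic, sublinear and zero at the origin, so $V=0$. Suppose that $d>0$. Since $[V]_{1/2}<\infty$ and $V(0)=0$,
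\[
V(y)=\sum_{j\in\Z}\big(\Delta_jV(y)-\Delta_jV(0)\big).
\]
Since $\Delta V=\nabla^\perp\Div Z$, we have $\Delta_jV=4^j\psi(2^j\cdot)*Z$ for a fixed matrix $\psi$ of Schwartz functions. We bound the $j$th term of the sum as follows.
\begin{itemize}
\item If $2^{-j}\ge\br y$, a bound on $\nabla\Delta_jV$ shows that it is at most $Cd\,|y|\,2^{j/4}$.
\item If $d\le2^{-j}<\br y$, it is at most $Cd\br y^{3/4}$.
\item If $2^{-j}<d$, it is at most $C2^{-j}$, because $V$ is Lipschitz.
\end{itemize}
Hence $|V(y)|\le Cd\br y^{3/4}\log(\br y/d)$. For $\br y\ge d^{-4}$ we use instead $|V(y)|\le C|y|^{1/2}\le Cd\br y^{3/4}$. It follows that $d'\le Cd\log(1/d)$ as long as $d\le\frac12$. Since $d(0)=0$, Osgood's lemma gives $d\equiv0$.
\end{proof}

\begin{definition}\label{def:add}
To \emph{add a wave} to a path $S_t$ at time $t_0$, with direction $v\ne0$ and amplitude $b\in\R$, is to replace $S_t$, for $t\ge t_0$, by
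\[
S_t+be^{-\gamma(t-t_0)}\Pi(v_t),\qquad\text{where }\dot v_t=S_tv_t,\quad v_{t_0}=v .
\]
\end{definition}

Suppose that $t_0=0$ and $|v|=1$, and let $A_t$ be the fundamental matrix of $S_t$. The fundamental matrix of the new path is then
\begin{equation}\label{eq:shear}
A_t\big(I+bJ_t\Pi(v)\big),\qquad J_t=\int_0^te^{-\gamma s}|A_sv|^{-2}\dd s .
\end{equation}
To check this, differentiate and use the identities $\Pi(A_tv)A_t=|A_tv|^{-2}A_t\Pi(v)$ and $\Pi(v)^2=0$.

\subsection{Blocks and the hierarchy}

Let $G=\lceil p^{-1/10}\rceil$. Call $m\in\cW$ a \emph{start} if there is no wave at the times $m-G,\dots,m-1$. If $m'$ is the next start, we call $[m,m')$ a \emph{block}. The block is \emph{regular} if
\[
\text{it contains at most two waves},\qquad m'-m\le G^{20},\qquad\Xi(m-)\le1 .
\]
Regularity depends only on $\cW$. Since $e^{\gamma t/4}\Xi(t)$ is nondecreasing, Lemma~\ref{lem:lip}(a) gives a constant $\bar\Lambda=\bar\Lambda(\gamma,F,a)$ such that, for a regular block,
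\begin{equation}\label{eq:regblock}
\Lambda(t)\le\bar\Lambda\,e^{\gamma(m-t)_+/4}\qquad\text{for }0\le t<m'.
\end{equation}
We call the block \emph{$\delta$-separated} if $Re^{-\gamma m/2}\le\delta$, and if any two of the numbers $1$ and $r_n$, for $n\ge1$ with $|n-m|\le1/\delta$, differ by a factor of at least $1/\delta$.

Fix a regular block. Let $n_*$ be the wave in the block with the largest $r_n$. List all the waves before time $m'$ as $n_1,\dots,n_I$, in order of increasing $r_n$. The partial sums of the true velocity gradient are
\[
\widehat S^0_t=\nabla\cB\omega^\flat_t(x_t),\qquad\widehat S^i_t=\widehat S^{i-1}_t+\nabla\cB\zeta^{n_i}_t(x_t),
\]
so that $\widehat S^I_t=\nabla u_t(x_t)$. For $t\ge n_i$ let $\hat v^i_t$ solve $\frac{\mathrm d}{\mathrm dt}\hat v^i_t=\widehat S^{i-1}_t\hat v^i_t$ with $\hat v^i_{n_i}=\sigma_{n_i}^\perp$. Put
\[
c^i_t=\mathbf 1_{t\ge n_i}\,ae^{-\gamma(t-n_i)}\cos\theta_{n_i}.
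\]

We now define the \emph{hierarchy} on $[n_*,m')$. Let $\bar u$ be the solution of System~\ref{sys} with all waves at times $n\ge n_*$ deleted. Let $S^0$ be defined like $\widehat S^0$, but with $\bar u$ and its trajectory from $x$ in place of $u$ and $x_t$. The bound \eqref{eq:regblock} holds for $\bar u$ as well. For $i=1,\dots,I$, let $S^i$ be obtained from $S^{i-1}$ by adding a wave at time $t_i=\max(n_i,n_*)$, with direction $\hat v^i_{t_i}$ and amplitude $c^i_{t_i}$. Let $A$ be the fundamental matrix of $S^I$ from time $n_*$ to time $m'$.

\begin{proposition}\label{prop:red}
There is $\delta=\delta(\gamma,F,a,p)>0$ such that every regular $\delta$-separated block satisfies
\[
\big|\log|\xi_{m'}|-\log|A\xi_{n_*}|\big|\le\tfrac14 .
\]
In particular, $\delta$ does not depend on $K$ or $R$.
\end{proposition}

\begin{proof}
Fix $\gamma,F,a,p$, and let constants depend on them. Consider any sequence of solutions, particles and regular $\delta$-separated blocks with $\delta\to0$. We omit the index of the sequence. Put
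\[
d_i=\int_{n_*}^{m'}|S^i_t-\widehat S^i_t|\dd t,\qquad\mathcal E_i=\int_{t_i}^{m'}\big|\nabla\cB\zeta^{n_i}_t(x_t)-c^i_t\Pi(\hat v^i_t)\big|\dd t .
\]
On the block, $\sum_i\sup_t|c^i_t|\le C$, and all the matrices $S^i$ and $\widehat S^i$ are uniformly bounded. By Gr\"onwall's inequality it suffices to show that $d_I\to0$. The same inequality, applied to the directions of the waves, gives $d_i\le(1+C\sup_t|c^i_t|)\,d_{i-1}+\mathcal E_i$. Therefore
\begin{equation}\label{eq:dI}
d_I\le C\Big(d_0+\sum_i\mathcal E_i\Big).
\end{equation}

\emph{Step 1: old pieces.} Fix $H$, and let $m-H\le t<m'$. By Lemma~\ref{lem:tr} and \eqref{eq:regblock}, a wave or a piece of $f$ created at time $s\le t$ generates a velocity gradient of size at most
\begin{equation}\label{eq:tail}
Ce^{-\gamma(t-s)}\Big(1+\int_s^t\Lambda\Big)\le C_He^{-\gamma(m-s)/2}.
\end{equation}
For the initial piece the corresponding bound is $C_HRe^{-\gamma m/2}\le C_H\delta$. In particular $\mathcal E_i\le Ce^{-\gamma(m-n_i)/2}$. By \eqref{eq:dI} and dominated convergence, it remains to prove that $d_0\to0$, and that $\mathcal E_i\to0$ when $n_i-m$ is a fixed integer.

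\emph{Step 2: $d_0\to0$.} Each deleted wave has velocity of size $O(\delta)$. The energy estimate gives $\|u_t-\bar u_t\|_{L^2}\le C\delta$ on the block. Both fields are uniformly Lipschitz there. Hence their difference tends to zero uniformly, and so do the differences of their flows and inverse flows.

For $s\ge m-H$, the two transported copies of $f_s$ are bounded in $C^1$ by $C_H$, and their difference tends to zero uniformly. The difference therefore tends to zero in $C^{1/2}$. By Schauder's estimate, the difference of the velocity gradients that they generate at the two particles tends to zero. The older pieces are controlled by Step 1. Letting $H\to\infty$ gives $d_0\to0$.

\emph{Step 3: the field seen by one wave.} Let $n_i-m$ be fixed, and write $k=k_{n_i}$. For a vector field $v$ and $n_i\le t<m'$, define on $\R^2$
\[
v^\sharp(t,y)=|k|\big(v(t,x_t+y/|k|)-v(t,x_t)\big).
\]
Let $U=(\cB\zeta^{n_i})^\sharp$ and $\zeta(t,y)=\zeta^{n_i}_t(x_t+y/|k|)$. Then $\partial_t\zeta+u^\sharp\cdot\nabla\zeta+\gamma\zeta=0$. By Lemma~\ref{lem:tr}, the four norms in Lemma~\ref{lem:uniq} are bounded along the sequence. We claim that
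\begin{equation}\label{eq:lin}
u^\sharp(t,y)-\widehat S^{i-1}_ty-U(t,y)\to0\qquad\text{uniformly in $t$ and locally uniformly in $y$.}
\end{equation}
Fix $H'$, and consider first the pieces created after time $m-H'$. Once $\delta$ is small, the separation condition applies to all of them.
\begin{itemize}
\item Let $v$ be the velocity of a piece of $f$, or of a wave $n_j$ with $j<i$. Then $[\nabla v]_{1/2}\le C_{H'}(\delta|k|)^{1/2}$. Hence $|v^\sharp(t,y)-\nabla v(t,x_t)y|\le C_{H'}\delta^{1/2}|y|^{3/2}$.
\item Let $v$ be the velocity of a wave $n_j$ with $j>i$. Then $[v]_{1/2}\le C_{H'}(\delta/|k|)^{1/2}$. Hence $|v^\sharp(t,y)|\le C_{H'}\delta^{1/2}|y|^{1/2}$.
\end{itemize}
By \eqref{eq:tail}, the remaining pieces contribute at most $C(e^{-\gamma H'/2}+\delta)|y|$ to \eqref{eq:lin}, with $C$ independent of $H'$. Letting $\delta\to0$ and then $H'\to\infty$ proves the claim.

\emph{Step 4: $\mathcal E_i\to0$.} Shift time so that $n_i=0$. Any subsequence has a further subsequence along which $m'$ is constant, $\sigma_{n_i}$ and $\theta_{n_i}$ converge, $\widehat S^{i-1}$ converges weakly-$*$ in $L^\infty$ to some $S$, and $\zeta$ converges locally uniformly. Then $\hat v^i$ converges uniformly to a solution of $\dot v=Sv$.

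For each $t$, the fields $U(t)$ are precompact in $C^1_{\rm loc}$. Two limit points have the same curl and divergence, so they differ by a harmonic field. This field is sublinear and vanishes at the origin, so it is zero. Thus $U(t)$ converges in $C^1_{\rm loc}$ for every $t$.

By \eqref{eq:lin}, the limit solves \eqref{eq:plane}. Since $k/|k|-\sigma_{n_i}\to0$ and $y\wedge\sigma^\perp=\sigma\cdot y$, its initial value is that of \eqref{eq:kw}. Lemma~\ref{lem:uniq} identifies the limit as the Kelvin wave. Finally, $\nabla U(t,0)=\nabla\cB\zeta^{n_i}_t(x_t)$. The integrand of $\mathcal E_i$ therefore tends to zero for every $t$, and it is bounded.
\end{proof}

\section{Expansion on average}\label{sec:exp}

\subsection{The gain from one wave}

In a regular block, every wave of higher frequency than $n_*$ was created more than $G$ time units before $n_*$. The next lemma treats this situation.

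\begin{lemma}\label{lem:gain}
Given $\gamma$, $a$ and $\Lambda_1$, the following holds for all large $G$ and all integers $1\le\ell\le G^{20}$. Let $S$ be a deterministic path of traceless matrices on $[0,\ell]$ with $|S_t|\le\Lambda_1$. Add waves to it at time $0$, in the following order.
\begin{itemize}
\item[(i)] First add a wave with direction $v$ and amplitude $a\cos\theta$, where the unit vector $v$ and the angle $\theta$ are independent and uniform.
\item[(ii)] Then add finitely many waves with deterministic unit directions $w_i$ and deterministic amplitudes $b_i$. Here $|b_i|\le ae^{-\gamma\tau_i}$ for distinct integers $\tau_i>G$.
\end{itemize}
Let $A^{\rm fin}_t$ be the resulting fundamental matrix. Then, for every unit vector $\xi$,
\[
\E\log|A^{\rm fin}_\ell\xi|\ge\log\frac a{8(1+\gamma+2\Lambda_1)}-1 .
\]
\end{lemma}

\begin{proof}
Constants may depend on $\gamma,a,\Lambda_1$. For large $G$ all the paths involved are bounded by $\Lambda_2=\Lambda_1+a+1$. Let $A_t$ and $A^*_t$ be the fundamental matrices before and after step (i).

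\emph{The random wave.} Let $w$ be a fixed unit vector and $t\ge1$. By \eqref{eq:shear},
\[
A^*_tw=A_tw+a\cos\theta\,J_t\,(w\wedge v)A_tv,\qquad J_t\ge\int_0^1e^{-(\gamma+2\Lambda_1)s}\dd s\ge\frac1{1+\gamma+2\Lambda_1}.
\]
Project this identity onto the direction of $A_tv$. If $v'$ is a unit vector least expanded by $A_t$, then $|A_tv|\ge|A_t|\,|v\wedge v'|$. We obtain
\begin{equation}\label{eq:Z}
|A^*_tw|\ge aJ_t|A_t|\,Z,\qquad Z=|\cos\theta-z|\,|w\wedge v|\,|v\wedge v'|,
\end{equation}
where $z\in\R$ depends on $v$ but not on $\theta$. We have $|\cos\theta-z|=\frac12|e^{2i\theta}-2ze^{i\theta}+1|$, so Jensen's formula gives $\E\log|\cos\theta-z|\ge-\log2$. The logarithm of each of the other two factors has mean $-\log2$. Since $|A_\ell|\ge1$, it follows that
\begin{equation}\label{eq:gain}
\E\log|A^*_\ell\xi|\ge\log\frac a{8(1+\gamma+2\Lambda_1)} .
\end{equation}
We also have $\sup_{z}\E|\cos\theta-z|^{-1/4}<\infty$, and so $\E Z^{-1/4}\le C$ by the Cauchy--Schwarz inequality in $v$. Since $|A^*_t|\le(1+aJ_t)|A_t|$, \eqref{eq:Z} gives
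\begin{equation}\label{eq:ratio}
\E\big(|A^*_t|/|A^*_tw|\big)^{1/4}\le C .
\end{equation}

\emph{The old waves.} Put $\rho=e^{\gamma G/10}$. Let $\mathcal D$ consist of $\xi$ and the $w_i$ with $\tau_i\le G^{21}$. Let $\Omega_0$ be the event that
\[
|A^*_t|\le\rho\,|A^*_tw|\qquad\text{for all }t\in[0,\ell]\text{ and }w\in\mathcal D .
\]
The ratio in \eqref{eq:ratio} changes by a factor of at most $e^{2\Lambda_2}$ in unit time. A union bound over $\mathcal D$ and the integer times gives $\PP(\Omega_0^c)\le CG^{41}\rho^{-1/4}$.

By \eqref{eq:shear}, the fundamental matrix after $i$ old waves is $A^*_tM^i_t$, where $M^0_t=I$ and
\[
M^i_t=M^{i-1}_t\big(I+b_iJ^i_t\,\Pi(w_i)\big),\qquad J^i_t=\int_0^te^{-\gamma s}|A^*_sM^{i-1}_sw_i|^{-2}\dd s .
\]
We show by induction that on $\Omega_0$ we have $|M^i_t-I|\le1/(2\rho)$ for all $t$. Whenever this bound holds, it implies
\begin{equation}\label{eq:half}
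|A^*_tM^i_tw|\ge\tfrac12|A^*_tw|\ge\frac1{2\rho}\qquad\text{for }w\in\mathcal D .
\end{equation}
Suppose that it holds for all indices below $i$, and let $j\le i$. If $\tau_j\le G^{21}$, then $J^j_t\le4\rho^2/\gamma$ by \eqref{eq:half}. In any case $J^j_t\le e^{2\Lambda_2\ell}/\gamma$. Hence, for large $G$,
\[
\sum_{j\le i}|b_j|J^j_t\le C\rho^2e^{-\gamma G}+C\exp\big(2\Lambda_2G^{20}-\gamma G^{21}\big)\le\frac1{4\rho}.
\]
Thus $|M^i_t-I|\le e^{1/(4\rho)}-1\le1/(2\rho)$, which closes the induction.

By \eqref{eq:half}, $\log|A^{\rm fin}_\ell\xi|\ge\log|A^*_\ell\xi|-\log2$ on $\Omega_0$. On $\Omega_0^c$ the two logarithms differ by at most $2\Lambda_2G^{20}$, and $G^{20}\PP(\Omega_0^c)\to0$ as $G\to\infty$. The lemma now follows from \eqref{eq:gain}.
\end{proof}

\subsection{Summing over the blocks}

\begin{lemma}\label{lem:sum}
The thresholds $a_0,p_0,K_0$ can be chosen so that the following holds for admissible $(a,p,K)$. Let $\nu=\kappa=0$, let $f$ be deterministic and satisfy Assumption~\ref{a:bdd}, and let $R$ be as in Lemma~\ref{lem:lip}. Then, for all $x$, all unit vectors $\xi$ and all integers $T\ge0$,
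\[
\E\log|\xi_T|\ge\tfrac34pT-C(\gamma,F,a,p,K,R).
\]
\end{lemma}

\begin{proof}
Take $a_0=8e^3(5+\gamma+2\Lambda_*)$ and fix $a\ge a_0$. In Steps 1 and 2, constants depend only on $\gamma,F,a$, and $p$ is small in terms of these. Let $\PP^m$ and $\E^m$ denote conditioning on the event that $m$ is a start. Put $L_m=\log(|\xi_{m'}|/|\xi_m|)$. We will show that
\begin{equation}\label{eq:block}
\E^mL_m\ge1\qquad\text{for all }m\ge m_0,
\end{equation}
where $m_0>G$ may depend on $p$ and $R$.

\emph{Step 1: irregular blocks.} The definition of $\Xi$ gives
\[
\E\,\Xi(n)\le e^{-\gamma/4}(1+pe^{C_1})\,\E\,\Xi(n-1)+pC_1e^{C_1}.
\]
Hence $\E\,\Xi(m-G-1)\le1$ for $m\ge m_0$. The event that $m$ is a start is independent of $\Xi(m-G-1)$. Therefore $\E^m\,\Xi(m-)\le e^{-\gamma G/4}$.

Under $\PP^m$ the gaps between successive waves after time $m$ are i.i.d.\ geometric variables, independent of $\Xi(m-)$. The block ends with the first gap longer than $G$. Let $Q$ be the number of waves in the block. Then
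\[
\PP^m(Q>j)\le(pG)^j,\qquad pG\le2p^{9/10},\qquad\E^m(m'-m)^4\le Cp^{-4}.
\]
Since $G^{20}\ge p^{-2}$, the block is irregular with probability at most $Cp^{9/5}$. By Lemma~\ref{lem:lip}(a),
\[
|L_m|\le\int_m^{m'}\Lambda\le\Lambda_*(m'-m)+CQe^{C_1Q}\big(\Xi(m-)+Q\big).
\]
We use independence for the term containing $\Xi(m-)$, and H\"older's inequality with exponents $4/3$ and $4$ for the other terms. This gives
\begin{equation}\label{eq:irr}
\E^m\big[|L_m|\,;\ \text{irregular}\big]\le Cp^{27/20}p^{-1}+Ce^{-\gamma G/4}\le Cp^{1/4}.
\end{equation}

\emph{Step 2: regular blocks.} The point $x_n$ depends only on the waves before time $n$. Hence the phases $\theta_n$ are i.i.d.\ uniform and independent of $\cW$, $(r_n)$ and $(\sigma_n)$. Moreover, the solution before time $n$ is a function of these variables with indices below $n$.

Condition on $\cW$ and on all the $r_n$. Suppose that the block is regular and $\delta$-separated, with $\delta$ as in Proposition~\ref{prop:red}. Condition also on $(\sigma_n,\theta_n)$ for all $n\ne n_*$. This fixes $\xi_{n_*}$ and $S^0$. It also fixes the initial direction and the amplitude of every wave in the hierarchy other than $n_*$. The pair $(\sigma_{n_*},\theta_{n_*})$ is still uniformly distributed.

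Let $i$ be the index with $n_i=n_*$. We apply Lemma~\ref{lem:gain} with $S=S^{i-1}$, with time origin $n_*$ and with $\ell=m'-n_*$. The waves created before time $m$ have total amplitude at most $1$ on the block.

If $Q=1$, then $\bar u$ has no waves from time $m$ on, so $|S^0_t|\le\Lambda_*+1$ on the block. We may take $\Lambda_1=\Lambda_*+2$. By the choice of $a_0$, Lemma~\ref{lem:gain} and Proposition~\ref{prop:red} show that the conditional mean of $L_m$ is at least $3-1-\frac14=\frac74$.

If $Q=2$, we may take $\Lambda_1=\bar\Lambda+a+1$. The interval $[m,n_*]$ has length at most $G$, and $\Lambda\le\bar\Lambda$ on it. The conditional mean of $L_m$ is therefore at least $-CG$. This case has probability at most $pG$.

\emph{Step 3: conclusion.} On a regular block that is not $\delta$-separated, $|L_m|\le\bar\Lambda G^{20}$. Increase $m_0$ so that $Re^{-\gamma m_0/2}\le\delta$. The probability that separation fails is then at most $\eps_K=C(\delta)/\log K$. Together with \eqref{eq:irr}, we obtain
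\[
\E^mL_m\ge\tfrac74\big(1-pG-Cp^{9/5}-\eps_K\big)-CpG^2-\bar\Lambda G^{20}\eps_K-Cp^{1/4}.
\]
Choosing $p$ small and then $K$ large proves \eqref{eq:block}. Neither choice depends on $R$.

Each $m>G$ is a start with probability $p(1-p)^G\ge\frac34p$. The sum of $L_m$ over the starts in $[m_0,T]$ differs from $\log|\xi_T|$ only by the contributions of two intervals. One runs from time $0$ to the first start not before $m_0$, and the other from $T$ to the first start after $T$. Their expected lengths are bounded independently of $T$. By Lemma~\ref{lem:lip}(b), $\Lambda\le\Lambda_K+C_3$ on both. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
For $n\ge n_0$ we have $\omega_n\in\cA$. We restart the equation at time $n$ and condition also on the future of $f$, which is independent of the future waves. Let $u^0$ be the Euler solution with the same state at time $n$ and the same force. By Lemma~\ref{lem:sum} there is $T\ge2/p$ such that, for the flow of $u^0$, the expectation in the proposition is at least $pT/2+1$. This $T$ is uniform in the state in $\cA$, in $f$, in $x$ and in $\xi$.

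On $[n,n+T]$ the energy estimate gives $\|u-u^0\|_{L^2}\le C\sqrt\nu$. Both fields are bounded in $C^{1,\alpha}$, so $u-u^0\to0$ in $C^1$ as $\nu\to0$, uniformly in the state and the force. By Gr\"onwall's inequality, $D\phi^\kappa_{n,n+T}$ is uniformly close to the Jacobian of the flow of $u^0$ whenever $\nu$ and $\sqrt\kappa\sup_{[n,n+T]}|\widetilde W-\widetilde W_n|$ are small. Both Jacobians and their inverses are bounded deterministically. The two expectations therefore differ by at most $1$ if $\nu$ and $\kappa$ are small.
\end{proof}

\section{Decay of a negative Sobolev norm}\label{sec:mix}

In this section $n\ge n_0$, $\nu,\kappa\le\delta_1$, and $\phi=\phi^\kappa$. The variable $\log|D\phi_{n,n+T}(x)\xi|$ is bounded, and by Proposition~\ref{prop:exp} its conditional mean is at least $1$. Since $e^{-y}\le1-y+y^2$ for $|y|\le1$, there is $\beta\in(0,1)$ with $\E_n|D\phi_{n,n+T}(x)\xi|^{-2\beta}\le1-\beta$. Iterating, we find a multiple $T_0$ of $T$ such that
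\begin{equation}\label{eq:negmom}
\E_n|D\phi_{n,n+T_0}(x)\xi|^{-2\beta}\le10^{-4}\qquad\text{for all $x$ and all unit vectors $\xi$.}
\end{equation}

\subsection{High frequencies}

For $M\ge1$ and $A\in SL_2(\R)$ let $\mu_A(k)=(1+|A^{-T}k|^2/M^2)^{1/2}$. For a weight $\mu$ on $\Z^2$ write $\|h\|_\mu=\|\mu\hat h\|_{\ell^2}$, and put $\|h\|_-=\|h\|_{\mu_I^{-\beta}}$. On mean-zero functions this norm is equivalent to that of $H^{-\beta}$, and $\|h\|_-\le\|h\|_{L^2}$. The next lemma is a version, for maps of low regularity, of estimates in \cite{BFPS,DD}.

\begin{lemma}\label{lem:high}
There are $M$ and $N_0$ such that $\E_n\|\cU_{n,n+T_0}h\|_-\le\frac14\|h\|_-$ whenever $P_{N_0}h=0$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_{n,n+T_0}$. By Proposition~\ref{prop:reg}, $D\phi$ obeys a deterministic $C^\alpha$ bound. Hence there are finitely many deterministic smooth real functions $\chi_i$ and points $y_i$ such that
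\[
\sum_i\chi_i^2=1,\qquad|D\phi(y)A_i^{-1}|\le2\ \text{ on the support of }\chi_i,\qquad\text{where }A_i=D\phi(y_i).
\]
The map $\psi\mapsto(\chi_i\,\psi\circ\phi)_i$ is an isometry from $L^2$ into $\bigoplus_iL^2$. If $M$ is large, the chain rule gives
\[
\sum_i\|\chi_i\,\psi\circ\phi\|_{\mu_{A_i}}^2\le\|\psi\|_{L^2}^2+M^{-2}\big(8\|\nabla\psi\|^2_{L^2}+C\|\psi\|^2_{L^2}\big)\le9\|\psi\|^2_{\mu_I}.
\]
By interpolation, the same inequality holds with every weight raised to the power $\beta$. The adjoint map sends $(\chi_ih)_i$ to $h\circ\phi^{-1}$. Therefore
\begin{equation}\label{eq:loc}
\|h\circ\phi^{-1}\|_-^2\le9\sum_i\sum_k\mu_{A_i}(k)^{-2\beta}\,|\widehat{\chi_ih}(k)|^2 .
\end{equation}
The same argument, applied to the map $(\psi_i)_i\mapsto\sum_i\chi_i\psi_i$, gives $\sum_i\|\chi_ih\|_-^2\le9\|h\|_-^2$ for large $M$. Fix such an $M$.

For $A\in SL_2(\R)$ we have $|A^{-T}k|=|Ak^\perp|$. So \eqref{eq:negmom} gives $\E_n\mu_{A_i}(k)^{-2\beta}\le2\cdot10^{-4}\mu_I(k)^{-2\beta}$ for $|k|>M$. Taking expectations in \eqref{eq:loc}, we get
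\[
\E_n\|h\circ\phi^{-1}\|_-^2\le9\sum_i\|P_M(\chi_ih)\|_{L^2}^2+\tfrac1{32}\|h\|_-^2 .
\]
The $\chi_i$ are smooth, so the first term is at most $\frac1{32}\|h\|_-^2$ when $P_{N_0}h=0$ and $N_0$ is large.
\end{proof}

\subsection{Low frequencies}

\begin{proof}[Proof of Proposition~\ref{prop:scr}]
Shift time so that $n=0$; the state at time $0$ then lies in $\cA$. Given integers $j<q$ and $T'\ge3q$, we define a reference velocity $\bar u$ on $[0,T']$ in three stages.
\begin{itemize}
\item Up to time $T'-2q$, it is the unforced Euler solution with friction starting from the given state.
\item During the next $q$ time units, it starts from rest and receives the impulse $a\cos x_1$ at each of the first $j$ integer times.
\item During the last $q$ time units, it does the same with $a\cos x_2$.
\end{itemize}
In the first stage Lemma~\ref{lem:tr}(a) gives $\|\nabla\bar u_t\|_\infty\le Ce^{-\gamma t}(1+\int_0^t\|\nabla\bar u\|_\infty)$. Hence $\int\|\nabla\bar u\|_\infty\le C$ over this stage. Its flow map $\Phi$ is bi-Lipschitz, uniformly in $T'$ and in the state. The other two stages are shear flows. Their maps are
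\[
(x_1,x_2)\mapsto(x_1,x_2+b\sin x_1)\qquad\text{and}\qquad(x_1,x_2)\mapsto(x_1-b\sin x_2,x_2),
\]
where $b\to ja/\gamma$ as $q\to\infty$. Let $\Psi_b$ be their composition.

For $k\ne0$ and any $l\in\Z^2$, a change of variables gives
\[
\int e^{ik\cdot\Psi_b(x)-il\cdot x}\dd x=\int e^{i(k_1-l_1)y_1+il_2b\sin y_1}\dd y_1\int e^{i(k_2-l_2)y_2-ik_1b\sin y_2}\dd y_2 .
\]
If $k_1=l_2=0$, the second factor vanishes. Otherwise the product tends to zero as $b\to\infty$, by stationary phase. Thus $e^{ik\cdot\Psi_b}\to0$ weakly in $L^2$. The functions $(P_Ng)\circ\Phi^{-1}$ with $\|g\|_{L^2}\le1$ lie in a fixed bounded subset of $H^1$, which is precompact in $L^2$. We can therefore fix $j$ so that, for all large $q$, the operator in the proposition has norm at most $\frac1{16}$ for the reference map $\Psi_b\circ\Phi$.

Now consider the following event. The waves in $(0,T']$ occur exactly at the prescribed times, with the prescribed wave vectors and with phases within $\delta$ of zero. In addition, $\int_0^{T'}\|f_t\|_{L^2}\dd t\le\delta$ and $\sup_{[0,T']}|\widetilde W-\widetilde W_0|\le1$. By independence and Assumption~\ref{a:pause}, this event has conditional probability at least some $\eta>0$, which does not depend on $n$, $\nu$ or $\kappa$.

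We have $\int_0^{T'}\|\nabla\bar u\|_\infty\le C_j$. At the two changes of stage, $\bar u$ jumps by at most $C_je^{-\gamma q}$ in $L^2$. On our event the energy estimate for $u-\bar u$, with the friction term retained, gives
\[
\int_0^{T'}\|u_t-\bar u_t\|_{L^2}\dd t\le C_je^{-\gamma q}+C_{j,T'}(\delta+\sqrt\nu).
\]
Since $\phi$ preserves area, Gr\"onwall's inequality bounds the $L^2$ distance between $\phi_{0,T'}$ and $\Psi_b\circ\Phi$ by $C_j$ times the sum of this integral and $\sqrt\kappa$. The finitely many matrix entries of $P_N\cU P_N$ are Lipschitz with respect to that distance. It remains to choose $q$ large and then, for any $T'\ge3q$, to choose $\delta$, $\nu$ and $\kappa$ small.
\end{proof}

\subsection{A supermartingale norm}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Let $B=(1+N_0^2/M^2)^{\beta/2}$, so that $\|P_{N_0}g\|_{L^2}\le B\|g\|_-$. On mean-zero functions define the norm
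\[
\cN(g)=\inf\big\{\|g'\|_{L^2}+B\|g''\|_-\ :\ g=g'+g'',\ P_{N_0}g''=0\big\}.
\]
The choices $g'=g$ and $g'=P_{N_0}g$ give the upper bounds in
\begin{equation}\label{eq:equiv}
\|g\|_-\le\cN(g)\le\min\big(\|g\|_{L^2},\,2B\|g\|_-\big).
\end{equation}
Consider any splitting $g=g'+g''$ as in the definition. By unitarity, Lemma~\ref{lem:high} and \eqref{eq:equiv},
\begin{equation}\label{eq:two}
\cN(\cU_{n,n+T_0}g')\le\|g'\|_{L^2},\qquad\E_n\,\cN(\cU_{n,n+T_0}g'')\le\tfrac12B\|g''\|_- .
\end{equation}
Taking the infimum over splittings gives the supermartingale property
\begin{equation}\label{eq:super}
\E_n\,\cN(\cU_{n,n+T_0}g)\le\cN(g).
\end{equation}
These estimates hold for all $g$ under the conditional law. They therefore apply to random $g$ determined by time $n$, and they can be iterated.

It remains to obtain a strict gain on $g'$. By \eqref{eq:equiv},
\[
\cN((I-P_N)h)\le\eps(N)\|h\|_{L^2},\qquad\eps(N)=2B(1+N^2/M^2)^{-\beta/2}.
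\]
Choose $N_1$ with $\eps(N_1)\le\frac18$. For $i=1,\dots,16$, apply Proposition~\ref{prop:scr} with $N=N_i$ and a time $T_i$ that is a multiple of $T_0$. Let $\eta_i\le1$ be the resulting probability, and choose $N_{i+1}>N_i$ with $\eps(N_{i+1})\le\eta_i/4$. Let $\delta_0$ be the minimum of $\delta_1$ and the sixteen values of $\delta_2$.

Suppose that $\|g'\|_{L^2}=1$. By orthogonality there is $i\le16$ with $\|(P_{N_{i+1}}-P_{N_i})g'\|_{L^2}\le\frac14$. Write $\cU=\cU_{n,n+T_i}$ and $h=(I-P_{N_{i+1}})g'$. On the event of Proposition~\ref{prop:scr},
\[
\cN(\cU P_{N_i}g')\le\tfrac18+\eps(N_i)\le\tfrac14,\qquad\text{and hence}\qquad\cN(\cU g')\le\tfrac12+\cN(\cU h).
\]
Off that event, $\cN(\cU g')\le1$. By \eqref{eq:super}, $\E_n\,\cN(\cU h)\le\cN(h)\le\eta_i/4$. Therefore
\begin{equation}\label{eq:strict}
\E_n\,\cN(\cU g')\le1-\frac{\eta_i}2+\frac{\eta_i}4=1-\frac{\eta_i}4 .
\end{equation}

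Let $T_*=\max_iT_i$ and $\eta_*=\min_i\eta_i$. By \eqref{eq:super}, the bounds \eqref{eq:strict} and \eqref{eq:two} persist up to time $n+T_*$. So for every splitting of $g$,
\[
\E_n\,\cN(\cU_{n,n+T_*}g)\le(1-\eta_*/4)\|g'\|_{L^2}+\tfrac12B\|g''\|_- .
\]
It follows that $\E_n\,\cN(\cU_{n,n+T_*}g)\le(1-\eta_*/4)\,\cN(g)$. We iterate this inequality and use \eqref{eq:equiv}. The time before $n_0$, and a final interval shorter than $T_*$, each cost a bounded factor by Proposition~\ref{prop:reg}.
\end{proof}

\section{Enhanced dissipation}

Let $\Lambda'\ge1$ be the deterministic bound on $\sup_t\|\nabla u_t\|_\infty$ given by Proposition~\ref{prop:reg}. Solutions of \eqref{eq:AD} satisfy
\begin{equation}\label{eq:en}
\frac{\mathrm d}{\mathrm dt}\|g_t\|_{L^2}^2=-2\kappa\|g_t\|_{H^1}^2,\qquad\frac{\mathrm d}{\mathrm dt}\|g_t\|_{H^1}^2\le2\Lambda'\|g_t\|_{H^1}^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ED}]
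By \eqref{eq:en}, $\|\cS^\kappa_{n,n+1}\|_{L^2\to H^1}\le C\kappa^{-1/2}$. The same bound for the adjoint equation gives $\|\cS^\kappa_{n,n+1}\|_{H^{-1}\to L^2}\le C\kappa^{-1/2}$. Recall that $\|\cS^\kappa_{1,n}\|_{H^1\to H^{-1}}\le X_{1,n}^{1/2}$. Hence
\[
\|g_t\|_{L^2}\le C\kappa^{-1}X_{1,n}^{1/2}\|g\|_{L^2}\qquad\text{for }t\ge n+1\ge2 .
\]
For $t\le2$ we use $\|g_t\|_{L^2}\le\|g\|_{L^2}$. We may therefore take $D'=C\sup_{n\ge1}e^{\lambda n}X_{1,n}^{1/2}$. Its moments are bounded by \eqref{eq:X}, exactly as for $D$. Integrating \eqref{eq:en} gives the lower bound, with $C=2\Lambda'$.
\end{proof}

\subsection{The cumulative Batchelor law}

The deduction of this law from uniform mixing follows \cite{BBPSbat}.

\begin{proof}[Proof of Corollary~\ref{cor:bat}]
Conditioning on the velocity and using the It\^o isometry, we have
\[
\E\|P_Ng_t\|_{L^2}^2=\int_0^t\E\|P_N\cS^\kappa_{t-\tau,t}b\|_{L^2}^2\dd\tau .
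\]
By \eqref{eq:X}, the integrand is at most $C\min(1,N^2e^{-c\tau/2})$. This gives the upper bound. By \eqref{eq:en}, the integrand is at least
\[
\|b\|_{L^2}^2-(\kappa+N^{-2})e^{2\Lambda'\tau}\|b\|_{H^1}^2 .
\]
If $\kappa\le N^{-2}$ and $N$ is large, this exceeds $\frac12\|b\|^2_{L^2}$ for all $\tau\le(\log N)/(2\Lambda')$. This gives the lower bound.
\end{proof}

\end{document}
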